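\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^{N-1}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bn}{\bar\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\title{The sharp range of well-posedness\\ of parabolic and elliptic $p$-Laplace systems\\ in the class of renormalized solutions}
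\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
Scalar monotone equations with $L^1$-data have unique renormalized solutions. We show that this is false for systems, already for the $p$-Laplacian with any $p\neq2$, and we find the exact integrability of the data which restores uniqueness. The system
\[\partial_tu-\Delta_pu=f\in L^1(0,T;L^r(\Omega;\R^m)),\qquad u(0)\in L^r(\Omega;\R^m),\qquad m\ge2,\]
is well-posed if and only if $r\ge 2p/(p+2\sqrt{p-1})$. We also find the sharp exponent for the elliptic system. Below the thresholds there are two renormalized solutions with the same data, and each of them is a limit of weak solutions with strongly converging bounded data. The parabolic counterexample is self-similar. The elliptic one comes from a periodic network with matrix-valued conductances.
\end{abstract}

\section{Introduction}

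The purpose of this paper is to decide whether the $L^1$-theory of nonlinear parabolic and elliptic equations extends to systems. For a single equation the theory is very general. Chlebicka, Gwiazda and Zatorska-Goldstein~\cite{CGZ} obtained a unique renormalized solution for integrable data and monotone operators of anisotropic Musielak--Orlicz growth. Their proofs of uniqueness and of convergence of approximations rely on the comparison principle, which is not available for vector-valued solutions. We show that both conclusions fail for the $p$-Laplace system, and we determine for which Lebesgue spaces of data they remain true.

Let $\Omega\subset\R^N$ be a bounded domain, $\Omega_T=(0,T)\times\Omega$, and
\[m\ge2,\qquad 1<p<\infty,\quad p\ne2,\qquad A(\xi)=|\xi|^{p-2}\xi,\qquad \Delta_pu=\dv A(\nabla u).\]
We look for $\R^m$-valued solutions to
\begin{equation}\label{P}
\partial_tu-\Delta_pu=f\ \text{ in }\Omega_T,\qquad u=0\ \text{ on }(0,T)\times\partial\Omega,\qquad u(0,\cdot)=u_0,
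\end{equation}
and to
\begin{equation}\label{E}
-\Delta_pu=f\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .
\end{equation}

The truncation of a vector is $T_L(u)=u\min\{1,L/|u|\}$. For integrable $f$ and $u_0$, a measurable map $u:\Omega_T\to\R^m$ is a \emph{renormalized solution} to~\eqref{P} if the following conditions hold.
\begin{itemize}
\item[(R1)] $T_L(u)\in L^p(0,T;W_0^{1,p}(\Omega;\R^m))$ for all $L>0$. We set $\nabla u=\nabla T_L(u)$ on $\{|u|<L\}$.
\item[(R2)] For all $S\in C_c^\infty(\R^m)$ and $\vp\in C_c^\infty([0,T)\times\Omega)$,
\[-\int_{\Omega_T}(S(u)-S(u_0))\,\partial_t\vp+\int_{\Omega_T}A(\nabla u):\nabla(DS(u)\vp)=\int_{\Omega_T}f\cdot DS(u)\,\vp .\]
\item[(R3)] $L^{-1}\int_{\{|u|<L\}}|\nabla u|^p\to0$ as $L\to\infty$.
\end{itemize}
We call $u$ \emph{approximable} if there are weak solutions $u_k$, with bounded data converging to $(f,u_0)$ in $L^1$, such that $u_k\to u$ and $\nabla u_k\to\nabla u$ in measure. For~\eqref{E} the definitions are the same, with the time variable and the first integral in (R2) omitted.

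The thresholds are
\begin{equation}\label{thr}
\theta_p=\left(\frac{\sqrt{p-1}-1}{\sqrt{p-1}+1}\right)^2,\qquad
r_p=1+\theta_p=\frac{2p}{p+2\sqrt{p-1}},\qquad
q_p=\frac{N(\theta_p+p-1)}{N(p-1)+p\theta_p}.
\end{equation}
We have $1<r_p<2$. If $p<N$, then $q_p$ lies strictly between $1$ and the duality exponent $Np/(Np-N+p)$. We prove two theorems.

\begin{theo}\label{theo:P}
Let $N\ge1$ and $r\ge1$.
\begin{itemize}
\item[(i)] If $r\ge r_p$, then for all $f\in L^1(0,T;L^r(\Omega;\R^m))$ and $u_0\in L^r(\Omega;\R^m)$ problem~\eqref{P} has a unique renormalized solution $u$. If $u_k$ are renormalized solutions whose data converge to $(f,u_0)$ in $L^1$, then $u_k\to u$ and $\nabla u_k\to\nabla u$ in measure. In particular, $u$ is the unique approximable solution.
\item[(ii)] If $r<r_p$, then there is $f\in L^1(0,T;L^r(\Omega;\R^m))$ such that~\eqref{P} with $u_0=0$ has two different renormalized solutions in $C([0,T];L^r(\Omega;\R^m))$. Both are approximable, with data converging in $L^1(0,T;L^r)\times L^r$. On $(\tau,T)\times\Omega$, for every $\tau>0$, the function $f$ is bounded and both are weak solutions.
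\end{itemize}
\end{theo}

\begin{theo}\label{theo:E}
Let $p<N$ and $q\ge1$.
\begin{itemize}
\item[(i)] If $q\ge q_p$, then for every $f\in L^q(\Omega;\R^m)$ problem~\eqref{E} has a unique renormalized solution. It has the stability property of Theorem~\ref{theo:P}(i), and it is the unique approximable solution.
\item[(ii)] If $q<q_p$, then there is $f\in L^q(\Omega;\R^m)$ such that~\eqref{E} has two different renormalized solutions. Both are approximable, with data converging in $L^q$. Away from one point, $f$ is bounded and both are weak solutions.
\end{itemize}
\end{theo}

\begin{rem}
Parts (ii) include $L^1$-data. They show that below the thresholds the solution operator, defined on bounded data, has no extension which is continuous with respect to convergence in measure of the solutions. Hence no other notion of solution that agrees with weak solutions can restore well-posedness. Our examples use the right-hand side, and we do not decide whether uniqueness fails in~\eqref{P} when $f=0$.
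\end{rem}

The thresholds can be illustrated as follows.
\begin{itemize}
\item For $r\le2$, the condition $r\ge r_p$ reads $(1-2/p)^2+(1-2/r)^2\le1$. For $p=5$ and for $p=5/4$ it becomes $r\ge10/9$, in every dimension.
\item The exponent $q_p$ increases to $1+\theta_p/(p-1)$ as $N\to\infty$. Therefore~\eqref{E} is well-posed for $L^2$-data in all dimensions $N>p$ exactly when $p\ge4-2\sqrt2$. The same number bounds the range of the second-order estimates in~\cite{BCDM}.
\end{itemize}

\subsubsection*{State of art}

For $m=1$, solutions obtained by approximation go back to Boccardo and Gallou\"et~\cite{BG}. Uniqueness for $L^1$-data was proved for such solutions in~\cite{Da}, for entropy solutions in~\cite{B6}, and for renormalized solutions to parabolic problems in~\cite{BM}. For the Musielak--Orlicz setting see~\cite{CGZ,CGZ2,LZ}. Distributional solutions are not unique, by the examples of Serrin~\cite{Se} and, for the $p$-Laplacian, of Colombo and Tione~\cite{CT}. The additional solutions in these examples are neither renormalized nor approximable.

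For elliptic systems with measure data, existence is due to Fuchs and Reuling~\cite{FR} and to Dolzmann, Hungerb\"uhler and M\"uller~\cite{DHM1,DHM2}. Approximable solutions are now the standard class in the vectorial theory. They are the subject of the potential estimates of Kuusi and Mingione~\cite{KM}, of their Orlicz version~\cite{CYZ}, and of the second-order estimates of~\cite{CM,BCDM}. Uniqueness for integrable data is classical when $p=2$ or $p>N$, and it was proved for $p=N$ in~\cite{DHM3}. Other uniqueness results beyond the duality pairing concern spaces very close to $W^{1,p}$~\cite{GIS} or asymptotically linear operators~\cite{BDS,BBS}.

To our knowledge, uniqueness of approximable solutions with $L^1$-data was undecided for all the exponents $p$ in Theorems~\ref{theo:P} and~\ref{theo:E}.

\subsubsection*{Our approach}

Both thresholds come from one angle. The matrices $\xi-\eta$ and $A(\xi)-A(\eta)$ form an angle of at most
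\[\alpha=\arcsin\frac{|p-2|}{p},\qquad\text{and}\qquad\theta_p=\tan^2\frac\alpha2 .\]
As a result, testing the difference of two systems with $|u-v|^{r-2}(u-v)$ gives a nonnegative term when $r_p\le r\le2$. This is a nonlinear form of the known sector condition for $L^r$-dissipativity, see Cialdea and Maz'ya~\cite{CiM}. In Section~\ref{sec:conv} we localize this computation in the target space, which yields stability under $L^1$-perturbations.

For the counterexamples we identify $\R^2$ with $\C$. The difference $w=u-v$ solves a linear system whose coefficients we can influence, because $f$ is at our disposal. In one space dimension this system is $\partial_tw=\partial_y(c\,\partial_yw)$, and every argument of $c$ in $(-\alpha,\alpha)$ can be produced. In Section~\ref{sec:par} we find a self-similar $w$ which follows a logarithmic spiral over many scales and emerges from zero in $L^r$. The use of a self-similar force to obtain nonuniqueness is known from the work of Vishik~\cite{Vi} and of Albritton, Bru\'e and Colombo~\cite{ABC} on fluids. Spiralling self-similar solutions to linear equations with complex coefficients were used by Mooney~\cite{Mo}.

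In the elliptic case we need a singular solution, in the spirit of De Giorgi~\cite{DG} and Serrin~\cite{Se}, to a linear system which is a linearization of $\Delta_p$. In Section~\ref{sec:ell} we first find it on a network. We realize the network by good conductors separated by thin gaps, as in the theory of high-contrast composites~\cite{BK}, and then return to the nonlinear system by a fixed point argument.

Section~\ref{sec:main} completes the proofs of both theorems. The auxiliary lemmas are proved in the appendices.

\section{Preliminaries}

We write $A(\xi)=|\xi|^{p-2}\xi$ both for vectors and for matrices with the Euclidean norm, and $A'(\xi)$ for the derivative at $\xi\ne0$. The quantity
\[\E(\xi,\eta)=(A(\xi)-A(\eta)):(\xi-\eta)\]
is comparable to $(|\xi|+|\eta|)^{p-2}|\xi-\eta|^2$. Hence for every $\ve>0$
\begin{equation}\label{elem}
|\xi-\eta|^p\le C_\ve\,\E(\xi,\eta)+\ve|\eta|^p .
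\end{equation}

For bounded $f$ and $u_0\in L^2$, problem~\eqref{P} has a unique weak solution in $C([0,T];L^2)\cap L^p(0,T;W^{1,p}_0)$, see~\cite{Li}. In this space it depends continuously on $u_0\in L^2$. Weak solutions with data $(f,u_0)$ and $(g,v_0)$ satisfy
\begin{equation}\label{contr}
\|u(t)-v(t)\|_{L^2}\le\|u_0-v_0\|_{L^2}+\int_0^t\|f-g\|_{L^2}.
\end{equation}
By the chain rule, weak solutions to~\eqref{P} and~\eqref{E} are renormalized solutions.

\subsubsection*{Angles}

The next two lemmas are proved in Appendix~\ref{app:angles}. Let
\[\Psi(w)=\frac{(1+|w|^2)^{r_p/2}-1}{r_p},\qquad\Sigma=\{c\in\C\setminus\{0\}:\ |\arg c|<\alpha\}.\]
The set $\Sigma$ is an open convex cone.

\begin{lem}\label{lem:diss}
For every $M>0$ there is $c_M>0$ such that for $|w|\le M$ and $\xi,\eta\in\R^{m\times N}$
\[(A(\xi)-A(\eta)):D^2\Psi(w)(\xi-\eta)\ge c_M\,\E(\xi,\eta).\]
\end{lem}

\begin{lem}\label{lem:real}
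Consider $A$ on $\R^2=\C$.
\begin{itemize}
\item[(a)] For $\eta\in\C\setminus\{0\}$ and $c\in\Sigma$ there is $\zeta\ne0$ with $A'(\zeta)\eta=c\eta$.
\item[(b)] For every compact $K\subset\Sigma$ there are $\ve>0$ and a Lipschitz map $\zeta:K\to\C$ such that $|\zeta|\ge2\ve$ and $A(\zeta(c)+\ve)-A(\zeta(c))=\ve c$ for all $c\in K$.
\end{itemize}
\end{lem}

\subsubsection*{Entropy identities}

Here and in Section~\ref{sec:conv} we treat both problems together. In the elliptic case one omits the time variable, the initial data and the integrals over time slices. Integrals without a specified domain are taken over $\Omega_T$, respectively $\Omega$. The following lemma is proved in Appendix~\ref{app:ent}.

\begin{lem}\label{lem:ent}
Let $u,v$ be renormalized solutions with data $(f,u_0)$ and $(g,v_0)$. Put $\bu=(u,v)$, $\bu_0=(u_0,v_0)$, $\mathbf f=(f,g)$ and $\mathbf A=(A(\nabla u),A(\nabla v))$.
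\begin{itemize}
\item[(a)] If $H\in C_c^\infty(\R^{2m})$ and $DH(0)=0$, then for a.e.\ $t$
\[\int_\Omega H(\bu(t))+\int_{\Omega_t}\mathbf A:D^2H(\bu)\nabla\bu=\int_\Omega H(\bu_0)+\int_{\Omega_t}\mathbf f\cdot DH(\bu).\]
\item[(b)] If $H\in C^\infty(\R^m)$ is convex, Lipschitz and $H\ge H(0)=0$, then for a.e.\ $t$
\[\int_\Omega H(u(t))+\int_{\Omega_t}A(\nabla u):D^2H(u)\nabla u\le\int_\Omega H(u_0)+\int|f||DH(u)|.\]
Both integrands on the left are nonnegative.
\end{itemize}
\end{lem}

Taking $H(u)=L^2\big(\sqrt{1+|u|^2/L^2}-1\big)$ in (b), we obtain
\begin{equation}\label{energy}
\int_{\{|u|\le4L\}}|\nabla u|^p\le C\int|f||T_L(u)|+C\int_\Omega|u_0||T_L(u_0)|.
\end{equation}
Since $|\nabla T_L(u)|\le\min\{1,L/|u|\}|\nabla u|$ and $p>1$, summation over dyadic levels gives
\begin{equation}\label{trunc}
\int|\nabla T_L(u)|^p\le CL\,(\|f\|_{L^1}+\|u_0\|_{L^1}).
\end{equation}

\subsubsection*{Modifications of smooth maps}

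The last lemma is proved in Appendix~\ref{app:mod}. Its second part lets us make the coefficient $|\nabla U|^{p-2}$ large on a given set, whether $p>2$ or $p<2$.

\begin{lem}\label{lem:mod}
Let $N\ge2$, let $O\subset\R^N$ be open and let $U\in C^\infty(O;\R^2)$.
\begin{itemize}
\item[(a)] If $\{\nabla U=0\}$ is compact, then $U$ can be changed in an arbitrarily small neighbourhood of this set into a smooth map whose gradient vanishes nowhere.
\item[(b)] If $\nabla U$ vanishes nowhere, $K\Subset O$ is open and $\eta>0$, then there is $U_\eta\in U+C_c^\infty(K;\R^2)$ whose gradient vanishes nowhere and which satisfies $\int_K|\nabla U_\eta|^{2-p}<\eta$.
\end{itemize}
\end{lem}

\section{Convergence above the threshold}\label{sec:conv}

In this section $\theta=\theta_p$, $r=r_p$ and $q=q_p$. In the parabolic case let $X=L^1(0,T;L^r)$ and $X'=L^\infty(0,T;L^{r'})$. In the elliptic case let $X=L^q$ and $X'=L^{q'}$.

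We fix $f\in X$, $u_0\in L^r$, and renormalized solutions $u_k$ with data $(f_k,u_{0,k})$ such that
\[\delta_k:=\|f_k-f\|_{L^1}+\|u_{0,k}-u_0\|_{L^1}\to0 .\]
We call the data \emph{dominated} if $|f_k|\le|f|$ and $|u_{0,k}|\le|u_0|$. Throughout, $L\ge1$, and the constants do not depend on $k$ or $L$.

\subsubsection*{Step 1. A priori estimates}

\begin{prop}\label{prop:apriori}
The quantities
\[e_k(L)=\int_{\{|u_k|\le4L\}}|\nabla u_k|^p+\int|f||T_L(u_k)|\]
satisfy
\begin{equation}\label{small}
\lim_{L\to\infty}L^{\theta-1}\limsup_{k\to\infty}e_k(L)=0.
\end{equation}
Moreover, $\limsup_k|\{|u_k|>L\}|\le CL^{-\theta}$. For dominated data, $e_k(L)\le CL^{1-\theta}$ for all $k$.
\end{prop}

\begin{proof}
Let $\chi$ be smooth, even, nonincreasing on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define $j$ by $j(0)=j'(0)=0$ and $j''(s)=(1+s^2)^{(\theta-1)/2}\chi(s/L)$. Then $H(u)=j(|u|)$ is smooth and convex, and
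\[|DH(u)|\le C|T_L(u)|^\theta,\qquad c|T_L(u)|^r-C\le H(u)\le C|u|^r,\qquad D^2H(u)\ge j''(|u|)\,\mathrm{Id}.\]
Put $y_k=\||T_L(u_k)|^\theta\|_{X'}<\infty$. The right-hand side in Lemma~\ref{lem:ent}(b) is at most $C(1+y_k+L^\theta\delta_k)$.

In the parabolic case $\theta r'=r$, so the supremum in $t$ of the left-hand side is at least $cy_k^{r'}-C$. In the elliptic case $\theta q'=(\theta+p-1)N/(N-p)$. The Sobolev inequality for $(1+|T_L(u_k)|)^{(\theta+p-1)/p}-1$ then bounds the left-hand side from below by $cy_k^{(\theta+p-1)/\theta}-C$. Both exponents exceed $1$, so
\begin{equation}\label{yk}
y_k\le C(1+L^\theta\delta_k).
\end{equation}
This gives the bound for $|\{|u_k|>L\}|$. By~\eqref{energy},
\begin{equation}\label{ek}
e_k(L)\le C\int|f||T_L(u_k)|+C\int_\Omega|u_0||T_L(u_0)|+CL\delta_k .
\end{equation}
For dominated data the terms with $\delta_k$ can be omitted in~\eqref{yk} and~\eqref{ek}. The last assertion then follows from $L^{\theta-1}|T_L(u)|\le|T_L(u)|^\theta$.

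It remains to prove~\eqref{small}. By dominated convergence, $L^{\theta-1}\int_\Omega|u_0||T_L(u_0)|\to0$. Write $f=f^1+f^2$ with $f^1$ bounded and $\|f^2\|_X\le\ve$. By~\eqref{yk}, $\limsup_kL^{\theta-1}\int|f^2||T_L(u_k)|\le C\ve$. Next, with $s=r'$ or $s=q'$ respectively, and for any $M>0$,
\[L^{\theta-1}|T_L(u_k)|\le L^{\theta-1}M+M^{-\theta(s-1)}|T_L(u_k)|^{\theta s}.\]
So the contribution of $f^1$ vanishes when we let $k$, $L$ and $M$ tend to infinity, in this order.
\end{proof}

\subsubsection*{Step 2. Convergence in measure}

For a pair of indices we write $\bu=(u_k,u_l)$.

\begin{prop}\label{prop:cauchy}
For every $M>0$
\begin{equation}\label{cauchy}
\lim_{k,l\to\infty}\int_{\{|\bu|\le M\}}|\nabla u_k-\nabla u_l|^p=0 .
\end{equation}
The sequences $(u_k)$ and $(\nabla u_k)$ converge in measure.
\end{prop}

\begin{proof}
Let $h\in C_c^\infty(\R^{2m};[0,1])$ be equal to $1$ on the unit ball and supported in the ball of radius $2$. We apply Lemma~\ref{lem:ent}(a) with
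\[H(u,v)=\Psi(u-v)\,h((u,v)/L).\]
Note that $0\le\Psi(w)\le|w|^r$ and $|D\Psi(w)|\le|w|^\theta$. The terms of $DH$ and $D^2H$ in which $h$ is differentiated are bounded by $CL^\theta$ and $CL^{\theta-1}$, respectively. They are supported in $\{L\le|\bu|\le2L\}$, where $L\le|T_L(u_k)|+|T_L(u_l)|$.

The remaining source term is $h(\bu/L)(f_k-f_l)\cdot D\Psi(u_k-u_l)$. Its integral and the initial term are at most $CL^\theta(\delta_k+\delta_l)$. The remaining second-order term is
\[h(\bu/L)\,(A(\nabla u_k)-A(\nabla u_l)):D^2\Psi(u_k-u_l)(\nabla u_k-\nabla u_l),\]
and Lemma~\ref{lem:diss} applies to it. Thus for $L\ge M$
\[c_M\int_{\{|\bu|\le M\}}\E(\nabla u_k,\nabla u_l)\le CL^{\theta-1}(e_k(L)+e_l(L))+CL^\theta(\delta_k+\delta_l).\]
We let $k,l\to\infty$ and then $L\to\infty$. By~\eqref{small} the left-hand side tends to zero, and~\eqref{elem} gives~\eqref{cauchy}. Together with the bound for $|\{|u_k|>L\}|$, this shows that $(\nabla u_k)$ is Cauchy in measure.

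Finally, the Poincar\'e inequality for $h(\bu/L)\min\{|u_k-u_l|,1\}$, with~\eqref{cauchy} and~\eqref{energy}, gives
\[\limsup_{k,l\to\infty}\int_{\{|\bu|\le L\}}\min\{|u_k-u_l|,1\}^p\le CL^{1-p}.\]
Hence $(u_k)$ is Cauchy in measure as well.
\end{proof}

\subsubsection*{Step 3. Uniform integrability of the truncated energy}

\begin{prop}\label{prop:equi}
For dominated data and every $M>0$, the functions $\one_{\{|u_k|\le M\}}|\nabla u_k|^p$ are uniformly integrable.
\end{prop}

\begin{proof}
Let $\tilde h\ge0$ be smooth, supported in $\{1/2<|\bu|<4\}$ and equal to $1$ on $\{1\le|\bu|\le2\}$. We apply Lemma~\ref{lem:ent}(a) with
\[H(u,v)=\big(\sqrt{1+|u|^2}-1\big)\,\tilde h((u,v)/L).\]
The terms of $D^2H$ in which $\tilde h$ is differentiated are $O(1/L)$. Moreover, $|DH(\bu)|\le C(|T_L(u_k)|+|T_L(u_l)|)/L$. Therefore
\[\int_{\{L\le|\bu|\le2L\}}\frac{|\nabla u_k|^p}{(1+|u_k|^2)^{3/2}}\le\frac CL(e_k(L)+e_l(L))+C\int_{\{|u_0|\ge L/3\}}|u_0|\le CL^{-\theta}.\]
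We sum this over the levels $2^iL$, $i\ge0$. For every measurable set $E$ we obtain
\[\int_{E\cap\{|u_k|\le M\}}|\nabla u_k|^p\le C_ML^{-\theta}+C\int_{\{|\bu|\le L\}}|\nabla u_k-\nabla u_l|^p+C\int_{E\cap\{|u_l|\le L\}}|\nabla u_l|^p .\]
First choose $L$ large. Then use~\eqref{cauchy} to fix $l$ such that the second term is small for all $k\ge l$. The third term is small when $|E|$ is small. The finitely many indices $k<l$ do not affect uniform integrability.
\end{proof}

\section{The parabolic construction}\label{sec:par}

Here $\R^2=\C$, so that $A(z_1z_2)=A(z_1)A(z_2)$. We fix $\rho\in(1,r_p)$ and put
\[a=\frac1\rho\in\Big(\frac12,1\Big),\qquad\lambda=1-a,\qquad\beta=\frac1{p+a(p-2)}>0.\]
For $p<2$ we also put $\nu=2(p-1)/(2-p)$, so that $\nu+1=p/(2-p)$.

\subsubsection*{Step 1. The profile of the difference}

\begin{lem}\label{lem:profile}
There are $F\in C^2([0,\infty);\C)$ and a Lipschitz function $c$ from $[0,\infty)$ to a compact subset of $\Sigma$ such that $A(F'')$ is Lipschitz and
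\begin{equation}\label{profile}
\lambda F-\xi F'=c\,A(F'').
\end{equation}
Near zero, $F(\xi)=\xi-\xi^{1+p'}$. For large $\xi$ the function $c$ is constant, and $F$ vanishes if $p>2$ and is a constant multiple of $\xi^{-\nu}$ if $p<2$.
\end{lem}

\begin{proof}
Write $S=\lambda F-\xi F'$. We call $F$ \emph{admissible} at $\xi>0$ if $F\ne0$, $S\ne0$ and $\mu:=\xi^2F''/S\in\Sigma$ at this point. The property is preserved by dilations of $\xi$ and by multiplication of $F$ by nonzero complex constants.

The function $F_0=\xi-\xi^{1+p'}$ is admissible on some interval $(0,\xi_0]$, since $S$ and $F_0''$ are negative there. Let
\[F_1=(1-\xi)_+^{2+1/(p-2)}\quad\text{if }p>2,\qquad F_1=\xi^{-\nu}\quad\text{if }p<2.\]
This function is admissible on $[1/2,1)$, respectively on $[1/2,\infty)$, since $S$ and $F_1''$ are positive there. We shall join $F_0$ to a dilated multiple of $F_1$ through admissible functions.

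In terms of $s=\log(\xi/\xi_0)$ and $z=\xi F'/F$, admissibility means that
\begin{equation}\label{ric}
z\ne\lambda,\qquad\mu=\frac{\dot z+z^2-z}{\lambda-z}\in\Sigma .
\end{equation}
Let $z_0$ be the value of $z$ for $F_0$ at $\xi_0$, and let $z_1$ be its value for $F_1$ at $1/2$. Both are real and different from $\lambda$. We need a path from $z_0$ to $z_1$ satisfying~\eqref{ric}.

Put $\kappa=\sqrt{\rho-1}$, $\omega=\kappa/\rho$ and $b=\lambda-i\omega$. Since $\lambda=\kappa^2/\rho$, we have $b=-i\kappa(1+i\kappa)/\rho$ and
\[\mu_*:=1-2b=\frac{(1+i\kappa)^2}{\rho},\qquad\lambda\mu_*=-b^2 .\]
The assumption $\rho<r_p$ says precisely that $\arg\mu_*=2\arctan\kappa<\alpha$. Thus $\mu_*\in\Sigma$. For $y=z-b$, condition~\eqref{ric} becomes
\begin{equation}\label{ric2}
y\ne i\omega,\qquad\mu=\mu_*+\frac{\dot y+y^2}{i\omega-y}\in\Sigma .
\end{equation}
For $L>0$ consider
\[y_0(s)=\frac1{s+(z_0-b)^{-1}},\qquad y_1(s)=\frac1{s-L+(z_1-b)^{-1}}.\]
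The imaginary part of $1/y_j$ equals $-\omega/((z_j-\lambda)^2+\omega^2)$, which lies in $(-1/\omega,0)$. Hence $y_j$ is finite and different from $i\omega$ for all real $s$. As $\dot y_j+y_j^2=0$, both functions satisfy~\eqref{ric2}.

Let $\chi$ be smooth, equal to $0$ on $[0,1/3]$ and to $1$ on $[2/3,1]$. On $[0,L]$ put
\[y=(1-\chi(s/L))\,y_0+\chi(s/L)\,y_1.\]
On $[L/3,2L/3]$ we have $y=O(L^{-1})$ and $\dot y=O(L^{-2})$. So for large $L$ the function $y$ satisfies~\eqref{ric2} on all of $[0,L]$, and $z=b+y$ joins $z_0$ to $z_1$.

We continue $z$ to $s<0$ by means of $F_0$, and to $s>L$ by means of a dilate of $F_1$. The result is continuous, and smooth except at $s=0$ and $s=L$. For a given value of $z$, the set of values of $\dot z$ allowed by~\eqref{ric} is open and convex. At each junction it contains both one-sided derivatives. Therefore mollification of $z$ in small neighbourhoods of the junctions preserves~\eqref{ric}. Integrating $\xi F'=zF$, we obtain a smooth admissible function which starts as $F_0$ and ends as a dilated multiple of $F_1$. If $p>2$, we extend it by zero.

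Define $c=S/A(F'')$, so that $\arg c=-\arg\mu$. It remains to inspect the two ends.
\begin{itemize}
\item Near $0$, the function $A(F'')$ is a negative multiple of $\xi$, and $S=-\xi(a-(a+p')\xi^{p'})$.
\item For $F_1$ and $p>2$, both $S$ and $A(F_1'')$ equal $(1-\xi)^{(p-1)/(p-2)}$ times a function which is smooth and positive on $[1/2,1]$. We extend $c$ as a constant beyond the support of $F$.
\item For $F_1$ and $p<2$, both are positive multiples of $\xi^{-\nu}$, because $(\nu+2)(p-1)=\nu$.
\end{itemize}
All the assertions follow.
\end{proof}

\subsubsection*{Step 2. Two solutions on the line}

\begin{prop}\label{prop:line}
There are two different even functions $\cU,\cV\in C^1(\R;\C)$ and a function $\Phi\in L^1(\R)\cap L^\infty(\R)$ with the following properties. The functions $A(\cU')$ and $A(\cV')$ are bounded and Lipschitz. For large $|\xi|$, the functions $\cU,\cV$ vanish if $p>2$ and are constant multiples of $|\xi|^{-p/(2-p)}$ if $p<2$. The functions
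\[U(t,y)=t^{-a\beta}\,\cU(yt^{-\beta}),\qquad V(t,y)=t^{-a\beta}\,\cV(yt^{-\beta})\]
satisfy, for $t>0$,
\begin{equation}\label{line}
\partial_tU-\partial_yA(\partial_yU)=\partial_tV-\partial_yA(\partial_yV)=t^{-a\beta-1}\Phi(yt^{-\beta}).
\end{equation}
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:real}(b) to the range of $c$, and let $K=\beta^{1/(p-2)}$. Define even functions vanishing at infinity by
\[\cU'=K(\zeta(c)+\ve)F'',\qquad\cV'=K\zeta(c)F''\qquad\text{for }\xi\ge0 .\]
Their regularity and their behaviour at infinity follow from Lemma~\ref{lem:profile}. Here we use that $F''(0)=0$, that $A$ is multiplicative, and that $\zeta$ and $\zeta+\ve$ stay away from zero. For $\xi\ge0$ we have, by~\eqref{profile},
\[\cU-\cV=K\ve F'\not\equiv0,\qquad A(\cU')-A(\cV')=K^{p-1}\ve\,cA(F'')=\beta K\ve(\lambda F-\xi F').\]
By the choice of $\beta$, the function $U$ satisfies~\eqref{line} with
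\[\Phi=-\beta(a\,\cU+\xi\,\cU')-(A(\cU'))'.\]
Since $(\lambda F-\xi F')'=-(aF'+\xi F'')$, the profile $\cV$ gives the same $\Phi$. This function is bounded. It has compact support if $p>2$ and is $O(|\xi|^{-\nu-1})$ if $p<2$.
\end{proof}

\section{The elliptic construction}\label{sec:ell}

In this section $p<N$. We fix $\theta\in(0,\theta_p)$ and put
\[\gamma=\frac{N-p}{\theta+p-1},\qquad\sigma=N-p-\gamma(p-2)=\gamma(1+\theta).\]
Our goal is the following local statement.

\begin{prop}\label{prop:local}
There are $\ell>0$ and $U\in C^\infty(\R^N\setminus\{0\};\R^2)$ such that $\nabla U$ vanishes nowhere and $U(e^{-2\ell}x)=e^{2\ell\gamma}U(x)$. There is also a $C^2$ map $V$ on a punctured neighbourhood of $0$ such that
\[\Delta_pV=\Delta_pU,\qquad|\nabla^j(V-U)|=o(|x|^{-\gamma-j})\quad\text{as }x\to0,\quad j=0,1,2,\]
and $\E(\nabla U,\nabla V)$ is not integrable in any neighbourhood of $0$.
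\end{prop}

We use the coordinates $x=e^{-s}\omega$ on the cylinder $\cC=\R\times\Sp$, and we denote the gradient on $\cC$ by $\bn$. Then
\[\int A(\nabla U):\nabla\vp\,dx=\int_\cC e^{-(N-p)s}A(\bn U):\bn\vp .\]
The number $\ell$ is chosen in Step~1. A \emph{background} is a smooth map $U:\cC\to\R^2$ with $\bn U\ne0$ everywhere and $U(s+2\ell,\omega)=e^{2\ell\gamma}U(s,\omega)$. The linearization of $\Delta_p$ at $U$ corresponds to the symmetric positive definite tensor
\[B_U=e^{-(N-p)s}A'(\bn U),\qquad B_U(s+2\ell,\omega)=e^{-2\ell\sigma}B_U(s,\omega).\]

For $\beta\in\C$ let $X_\beta$ be the space of $w\in H^1_{\rm loc}(\cC;\C^2)$ with $w(s+2\ell,\omega)=e^{2\ell\beta}w(s,\omega)$. Here $\C^2$ is the complexification of the target, and all products are extended bilinearly. This is unrelated to the identification $\R^2=\C$, which we use only to write down particular real vectors. For $w\in X_\beta$ and $\vp\in X_{\sigma-\beta}$ the function $B_U\bn w:\bn\vp$ is periodic, and we set
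\[\mathfrak a_U(w,\vp)=\int_\cM B_U\bn w:\bn\vp,\qquad\cM=(\R/2\ell\Z)\times\Sp.\]
We call $\beta$ an \emph{exponent} of $U$ if $\mathfrak a_U(w,\cdot)=0$ for some nonzero $w\in X_\beta$. Such a $w$ is a smooth solution to the linearized system on $\cC$.

The substitution $w=e^{\beta s}W$, $\vp=e^{(\sigma-\beta)s}\Phi$ turns $\mathfrak a_U$ into a polynomial family of operators $H^1(\cM)\to H^{-1}(\cM)$. By G\aa rding's inequality they are Fredholm of index zero. The number $\sigma/2$ is not an exponent, because $\mathfrak a_U(w,\bar w)=0$ forces $w$ to be constant and hence zero. By the analytic Fredholm theorem, the exponents form a discrete set.

In Steps 1--3 we find a background with an exponent in the strip
\begin{equation}\label{strip}
\sigma/2<\operatorname{Re}\beta<\gamma .
\end{equation}
The lower bound means that $w$ has infinite energy. The upper bound means that $w$ is less singular than $U$.

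\subsubsection*{Step 1. A network}

Fix $\vartheta\in(\theta,\theta_p)$. Then $\beta_0=\sigma/(1+\vartheta)$ satisfies~\eqref{strip}. For a large integer $J$ put
\[\phi=\frac\pi J,\qquad z=e^{\phi/\sqrt\vartheta},\qquad\ell=\frac{\log z}{\beta_0},\qquad\psi=\arctan\frac{\cos\phi-z^{-\vartheta}}{\sin\phi}.\]
Then $e^{-\sigma\ell}z=z^{-\vartheta}$ and
\begin{equation}\label{kirch}
\cos\psi=z^{\vartheta}\cos(\phi+\psi).
\end{equation}
As $J\to\infty$, both $\psi$ and $\arg(ze^{i\phi}-1)$ tend to $\arctan\sqrt\vartheta<\alpha/2$. We fix $J\ge3$ such that their sum lies in $(0,\alpha)$. By Lemma~\ref{lem:real}(a), for $j\in\Z/2J\Z$ there are nonzero vectors $\zeta_{j,\pm}\in\R^2=\C$ with
\begin{equation}\label{zeta}
A'(\zeta_{j,\pm})\big(e^{ij\phi}(ze^{\pm i\phi}-1)\big)=e^{ij\phi\mp i\psi}.
\end{equation}

The nodes of the network are the pairs $(k,j)\in\Z\times\Z/2J\Z$ with $j\equiv k\pmod 2$. The edge $e=(k,j,\pm)$ leads from $(k,j)$ to $(k+1,j\pm1)$. Its conductance is the symmetric positive definite $2\times2$ matrix
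\[C_e=e^{-\sigma k\ell}A'(\zeta_{j,\pm}).\]
The network is connected. For a function $c$ on the nodes, $[c]_e$ denotes its increment along $e$.

Take the $\R^2$-valued function $c^0_{k,j}=z^ke^{ij\phi}$. By~\eqref{zeta}, its current along $e$ is $C_e[c^0]_e=z^{-\vartheta k}e^{ij\phi\mp i\psi}$. The currents on the two edges leaving $(k,j)$ add up to $2z^{-\vartheta k}e^{ij\phi}\cos\psi$. Those on the two edges entering it add up to $2z^{-\vartheta(k-1)}e^{ij\phi}\cos(\phi+\psi)$. By~\eqref{kirch} the two sums agree, so $c^0$ satisfies Kirchhoff's law.

Now let $c,c'$ be $\C^2$-valued, with $c_{k+2,j}=e^{2\ell\beta}c_{k,j}$ and $c'_{k+2,j}=e^{2\ell(\sigma-\beta)}c'_{k,j}$. They are determined by their values for $k=0,1$, which form vectors in $\C^{4J}$. In these coordinates the bilinear form
\[\mathsf D(\beta)(c,c')=\sum_{e=(k,j,\pm),\ k\in\{0,1\}}C_e[c]_e\cdot[c']_e\]
is a square matrix which is entire in $\beta$. Summation by parts and Kirchhoff's law give $\mathsf D(\beta_0)(c^0,\cdot)=0$. On the other hand, $\mathsf D(\sigma/2)$ is real, symmetric and positive definite. Hence $\beta_0$ is an isolated zero of $\det\mathsf D$. We fix a closed disc $\mathcal D$ centred at $\beta_0$ and contained in the strip~\eqref{strip}, such that $\det\mathsf D\ne0$ on $\partial\mathcal D$.

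\subsubsection*{Step 2. Perfect conductors and thin gaps}

For small $\delta\ge0$ consider the connected open sets
\[\Lambda_j^\delta=\{\omega\in\Sp:\ \omega_1+i\omega_2=\varrho e^{it},\ \varrho>\delta,\ |t-j\phi|<\phi-\delta\}.\]
Choose small geodesic balls $P_{j,\pm}\Subset\Lambda_j^0\cap\Lambda^0_{j\pm1}$ with pairwise disjoint closures and with the same measure $|P|$. Choose a smooth function $\zeta:\Sp\to\C\setminus\{0\}$ equal to $\zeta_{j,\pm}$ on $P_{j,\pm}$, for instance by interpolating logarithms. Put
\[U_0(s,\omega)=\frac{\ell}{2\pi i}\,e^{\gamma s}\big(e^{2\pi is/\ell}-1\big)\zeta(\omega)\in\C=\R^2.\]
With $d=\gamma\ell/(2\pi)$ we have $\partial_sU_0=e^{\gamma s}\big((1-id)e^{2\pi is/\ell}+id\big)\zeta\neq0$. So $U_0$ is a background. At $s=k\ell$ its gradient is $e^{\gamma k\ell}\zeta\otimes ds$. Therefore, for $e=(k,j,\pm)$ and every vector $\eta$,
\begin{equation}\label{plate}
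B_{U_0}(\eta\otimes ds)=(C_e\eta)\otimes ds\qquad\text{on the plate }\Pi_e:=\{k\ell\}\times P_{j,\pm}.
\end{equation}

To the node $(k,j)$ we assign the \emph{core} $((k-1)\ell+\delta,k\ell-\delta)\times\Lambda_j^\delta$. The complement of the cores in $\cM$ has measure tending to $0$ with $\delta$. By the Sobolev and H\"older inequalities, $\|W\|_{L^2}\le o(1)\|W\|_{H^1}$ for $W\in H^1(\cM)$ vanishing on the cores. Hence we can fix $\delta\in(0,\ell/4)$ such that $P_{j,\pm}\Subset\Lambda_j^\delta\cap\Lambda_{j\pm1}^\delta$ and
\begin{equation}\label{coer}
\operatorname{Re}\mathfrak a_{U_0}\big(e^{\beta s}W,e^{(\sigma-\beta)s}\overline W\big)\ge c\|W\|^2_{H^1(\cM)}
\end{equation}
for all such $W$ and all $\beta\in\mathcal D$.

Let $0<h<\delta/2$. For each edge $e=(k,j,\pm)$ we attach the \emph{pillar} $(k\ell-2\delta,k\ell-h)\times P_{j,\pm}$ to the core of its initial node. We attach the pillar $(k\ell+h,k\ell+2\delta)\times P_{j,\pm}$ to the core of its final node. The two pillars are separated by the \emph{gap}
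\[G_e=(k\ell-h,k\ell+h)\times P_{j,\pm}.\]
The \emph{cell} $K_n$ of a node $n$ is the union of its core and its four pillars. The cells are open and connected, and their closures are disjoint.

We call $\beta$ a \emph{constrained exponent} if there is a nonzero $w\in X_\beta$, constant on each cell, such that $\mathfrak a_{U_0}(w,\vp)=0$ for all $\vp\in X_{\sigma-\beta}$ which are constant on each cell.

\begin{lem}\label{lem:gaps}
For small $h$ there is a constrained exponent in the interior of $\mathcal D$, and there is none on $\partial\mathcal D$.
\end{lem}

\begin{proof}
The constants below do not depend on $h$ or on $\beta\in\mathcal D$. Norms are taken over the period $-\ell/2<s<3\ell/2$.

For $n=(k,j)$ let $d_n$ be the distance to $K_n$. Let $d_n'$ be the distance to the union of the other cells and of $\{|s-k\ell|\ge2\ell\}$. The function $\chi_n=d_n'/(d_n+d_n')$ equals $1$ on $K_n$ and $0$ on the other cells, and $|\bn\chi_n|\le1/(d_n+d_n')$. Distinct cells come close to each other only across the gaps. Therefore
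\[d_n+d_n'\ge c\,\Big(h+\dist\Big(\cdot,\bigcup_e\Pi_e\Big)\Big).\]
Near a plate, but outside the cells and gaps, the distance to the plate is the distance to its rim, which has codimension two. So the integral of $|\bn\chi_n|^2$ outside the gaps is $O(\log(1/h))$. In $G_e$, for small $h$, the function $\chi_n$ is affine in $s$ and independent of $\omega$ if $n$ is an end of $e$. Otherwise its gradient is bounded there. Thus for $c$ as in Step~1 the function $Ic=\sum_nc_n\chi_n\in X_\beta$ satisfies
\begin{equation}\label{Ic}
\bn(Ic)=\frac1{2h}\sum_e\one_{G_e}[c]_e\otimes ds+R,\qquad\|R\|_{L^2}\le C|c|\sqrt{\log(1/h)}.
\end{equation}
The same holds for $c'$. In $G_e$, identity~\eqref{plate} holds up to an error $O(h)$. Consequently
\begin{equation}\label{main}
2h\,\mathfrak a_{U_0}(Ic,Ic')=|P|\,\mathsf D(\beta)(c,c')+o(1)|c||c'|\qquad\text{as }h\to0 .
\end{equation}

Let $w\in X_\beta$ and $\vp\in X_{\sigma-\beta}$ vanish on all the cells. Then $\int_{G_e}\partial_sw=\int_{G_e}\partial_s\vp=0$. By~\eqref{plate}, the first term in~\eqref{Ic} thus contributes to $\mathfrak a_{U_0}(Ic,\vp)$ only through the error $O(h)$. Hence
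\begin{equation}\label{cross}
|\mathfrak a_{U_0}(Ic,\vp)|\le C\sqrt{\log(1/h)}\,|c|\,\|\vp\|_{H^1},\qquad
|\mathfrak a_{U_0}(w,Ic')|\le C\sqrt{\log(1/h)}\,|c'|\,\|w\|_{H^1}.
\end{equation}

Every element of $X_\beta$ which is constant on each cell can be written uniquely as $Ic+e^{\beta s}W$, where $W\in H^1(\cM)$ vanishes on the cells. The same is true for test functions. By~\eqref{coer} and the Lax--Milgram lemma we can eliminate $W$. The Schur complement $\mathsf S_h(\beta)$ is a $4J\times4J$ matrix, holomorphic near $\mathcal D$, and it is singular exactly at the constrained exponents. By~\eqref{coer} and~\eqref{cross} it differs from the matrix of $\mathfrak a_{U_0}(Ic,Ic')$ by $O(\log(1/h))$. So~\eqref{main} gives $2h\,\mathsf S_h\to|P|\,\mathsf D$ uniformly on $\mathcal D$. Rouch\'e's theorem, applied to the determinants, completes the proof.
\end{proof}

We fix such an $h$, and a constrained exponent $\beta_1$ in the interior of $\mathcal D$.

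\subsubsection*{Step 3. Removing the constraint}

We apply Lemma~\ref{lem:mod}(b) to the cells of one period and extend the result by scaling. This gives backgrounds $U_\eta$ which equal $U_0$ outside the cells and satisfy
\begin{equation}\label{resist}
\int_{K_n}|\bn U_\eta|^{2-p}\to0\qquad\text{as }\eta\to0,\text{ for every node }n .
\end{equation}

\begin{lem}\label{lem:exp}
For some $\eta>0$ the background $U_\eta$ has an exponent in $\mathcal D$.
\end{lem}

\begin{proof}
Choose a smooth real function $\tau$ on $\cC$ which is constant near the closure of each cell and satisfies $\tau(s+2\ell,\omega)=\tau(s,\omega)+2\ell$. Define $L_\eta(\beta):H^1(\cM)\to H^{-1}(\cM)$ by
\[\langle L_\eta(\beta)W,\Phi\rangle=\mathfrak a_{U_\eta}\big(e^{\beta\tau}W,e^{(\sigma-\beta)\tau}\Phi\big).\]
This is a polynomial family of Fredholm operators of index zero, which fails to be invertible exactly at the exponents of $U_\eta$. The weight $b_\eta=|e^{-\gamma s}\bn U_\eta|^{p-2}$ is periodic. Outside the cells it is bounded from above and below, independently of $\eta$. Let $E=\supp\bn\tau\subset\cM$. Uniformly in $\eta$ and in $\beta\in\mathcal D$,
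\begin{equation}\label{gard}
\operatorname{Re}\langle L_\eta(\beta)W,\overline W\rangle\ge c\int_\cM b_\eta|\bn W|^2-C\int_E|W|^2 .
\end{equation}
We use the norms
\[\|W\|_\eta=\Big(\int_\cM b_\eta|\bn W|^2\Big)^{1/2}+\|W\|_{L^1(\cM)}.\]

Let $Y\subset H^1(\cM)$ be the subspace of maps which are constant on each cell. For $\Phi\in Y$, the integrand of $\langle L_\eta(\beta)W,\Phi\rangle$ vanishes on the cells, so this expression does not depend on $\eta$. It defines operators $L_*(\beta):Y\to Y'$. They are Fredholm of index zero by~\eqref{gard}, and they have a kernel exactly at the constrained exponents.

We first note a compactness property. Suppose that $\eta\to0$ and $\|W_\eta\|_\eta\le C$. By~\eqref{resist} and the Cauchy--Schwarz inequality, $\bn W_\eta\to0$ in $L^1$ on the cells. Outside the cells $\bn W_\eta$ is bounded in $L^2$. So $W_\eta$ is bounded in $W^{1,1}(\cM)$, and in $H^1$ on a neighbourhood of $E$. A subsequence converges in $L^1(\cM)$ and in $L^2(E)$ to some $W\in Y$, and the gradients converge weakly in $L^2$ outside the cells. If also $\beta_\eta\to\beta$, then
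\[\langle L_\eta(\beta_\eta)W_\eta,\Phi\rangle\to\langle L_*(\beta)W,\Phi\rangle\qquad\text{for all }\Phi\in Y.\]

Suppose now that the lemma is false, so that $L_\eta(\beta)$ is invertible for all $\beta\in\mathcal D$ and all $\eta$. Fix $F\in L^\infty(\cM;\C^2)$. We claim that
\begin{equation}\label{resolv}
\limsup_{\eta\to0}\ \max_{\beta\in\partial\mathcal D}\|L_\eta(\beta)^{-1}F\|_\eta<\infty.
\end{equation}
If not, then along a sequence $\eta\to0$ there are $\beta_\eta\to\beta\in\partial\mathcal D$ and $W_\eta$ such that $\|W_\eta\|_\eta=1$ and $L_\eta(\beta_\eta)W_\eta\to0$ in $L^\infty$. The limit $W$ satisfies $L_*(\beta)W=0$. By Lemma~\ref{lem:gaps}, $W=0$. Then~\eqref{gard} gives $\|W_\eta\|_\eta\to0$, which is a contradiction.

The map $\beta\mapsto L_\eta(\beta)^{-1}F$ is holomorphic. By the maximum principle and~\eqref{resolv}, the norms $\|L_\eta(\beta_1)^{-1}F\|_\eta$ stay bounded as $\eta\to0$. In the limit we find $W\in Y$ with
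\[\langle L_*(\beta_1)W,\Phi\rangle=\int_\cM F\cdot\Phi\qquad\text{for all }\Phi\in Y.\]
Functionals of this form are dense in $Y'$, and $L_*(\beta_1)$ has closed range. So $L_*(\beta_1)$ is onto and, having index zero, it is injective. This contradicts the choice of $\beta_1$.
\end{proof}

\subsubsection*{Step 4. The nonlinear system}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $U=U_\eta$ and $\beta\in\mathcal D$ be given by Lemma~\ref{lem:exp}, and let $w\in X_\beta$ be a corresponding solution. It is not constant, since $\operatorname{Re}\beta>0$. Hence one of its real and imaginary parts, which we call $w_0$, satisfies
\begin{equation}\label{lower}
\limsup_{k\to\infty}e^{-2k\ell\operatorname{Re}\beta}\,\|\bn w_0\|_{L^2(\{2k\ell<s<2(k+1)\ell\})}>0 .
\end{equation}

For $Z:\cC\to\R^2$ which is small in $C^1$ we write
\[e^{-(\gamma(p-1)+p)s}\big(\Delta_p(U+e^{\gamma s}Z)-\Delta_pU\big)=\cL Z+\cN(Z),\]
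where $\cL$ is the linear part. Since $\bn U\neq0$, the operator $\cL$ is strongly elliptic with smooth periodic coefficients. The remainder $\cN(Z)$ is a smooth function of $(s,\omega,Z,\bn Z,\bn^2Z)$, periodic in $s$, which vanishes to second order at $Z=0$.

Put $\mu=\gamma-\operatorname{Re}\beta>0$ and $Z_0=e^{-\gamma s}w_0$. Then $\cL Z_0=0$, and $Z_0$ and all its derivatives are $O(e^{-\mu s})$. The set of exponents is countable, so we can choose $\mu'\in(\mu,2\mu)$ such that no exponent has real part $\gamma-\mu'$. Fix an integer $n>N/2$. Then
\[\cL:\ e^{-\mu's}H^{n+2}(\cC)\to e^{-\mu's}H^n(\cC)\]
is an isomorphism. Indeed, the Floquet transform (see~\cite{Ku}) represents $e^{\mu's}\cL e^{-\mu's}$ as the direct integral, over $0\le t\le\pi/\ell$, of the operators
\[e^{(\mu'-it)s}\cL e^{-(\mu'-it)s}:\ H^{n+2}(\cM)\to H^n(\cM).\]
They are invertible, because $\gamma-\mu'+it$ is not an exponent. Their inverses are continuous in $t$ and thus uniformly bounded.

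Let $\chi(s)$ be smooth, equal to $0$ for $s\le0$ and to $1$ for $s\ge1$. Write $\|Z\|_*=\|e^{\mu's/2}Z\|_{H^{n+2}}$. We have $\|\chi Z_0\|_*<\infty$ and $\|\chi Z\|_*\le C\|e^{\mu's}Z\|_{H^{n+2}}$. The space $H^n(\cC)$ is an algebra embedded in $L^\infty$. Hence, for $Z,Z'$ supported in $\{s\ge0\}$ and small in $\|\cdot\|_*$,
\[\|e^{\mu's}(\cN(Z)-\cN(Z'))\|_{H^n}\le C(\|Z\|_*+\|Z'\|_*)\,\|Z-Z'\|_* .\]
So for small $\ve>0$ the map $Z\mapsto-\cL^{-1}\cN(\chi(\ve Z_0+Z))$ is a contraction of the ball of radius $\ve$ in $e^{-\mu's}H^{n+2}$. Let $Z_1$ be its fixed point. This function and its derivatives up to order two are continuous and $O(e^{-\mu's})$.

Put $V=U+e^{\gamma s}(\ve Z_0+Z_1)$ for $s>1$. Then $\Delta_pV=\Delta_pU$, and $V-U$ obeys the required bounds. The measure $\E(\nabla U,\nabla V)\,dx$ is comparable to $e^{-\sigma s}|\bn(V-U)|^2\,ds\,d\omega$. It has infinite mass near $x=0$ by~\eqref{lower}, since $\mu'>\mu$ and $2\operatorname{Re}\beta>\sigma$.
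\end{proof}

\section{The proofs of the main theorems}\label{sec:main}

\begin{proof}[Proof of Theorems~\ref{theo:P}(i) and~\ref{theo:E}(i)]
As $\Omega$ is bounded, we may assume that $r=r_p$ and $q=q_p$.

\textbf{Existence.} Let $u_k$ be the weak solutions with the dominated data $T_k(f)$, $T_k(u_0)$. By Proposition~\ref{prop:cauchy} they converge in measure to some $u$, and their gradients converge in measure too. Estimate~\eqref{trunc} gives (R1) and identifies the limit of the gradients as $\nabla u$. By Proposition~\ref{prop:equi} and Vitali's theorem we can pass to the limit in (R2). Fatou's lemma and Proposition~\ref{prop:apriori} give $\int_{\{|u|<L\}}|\nabla u|^p\le CL^{1-\theta_p}$, and (R3) follows.

\textbf{Stability and uniqueness.} Let $v_k$ be renormalized solutions whose data converge to $(f,u_0)$ in $L^1$. Proposition~\ref{prop:cauchy}, applied to the sequence $v_1,u,v_2,u,\dots$, shows that $v_k\to u$ and $\nabla v_k\to\nabla u$ in measure. Taking a constant sequence $(v_k)$ we obtain uniqueness.
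\end{proof}

In the two remaining proofs we may assume that $m=2$, since further components can be set equal to zero.

\begin{proof}[Proof of Theorem~\ref{theo:P}(ii)]
Choose $\rho\in(r,r_p)$ and take $U,V$ from Proposition~\ref{prop:line}. We may assume that $B(0,3R)\Subset\Omega$. We place the singularity on a sphere by putting $y=|x|-2R$.

\textbf{Localization.} Let $t_0<\min\{T,1\}$ be small, and let $0<t\le t_0$. If $p>2$, then $U$ and $V$ are supported in $\{|y|<R/2\}$, and we set $\tilde u(t,x)=U(t,y)$ and $\tilde v(t,x)=V(t,y)$.

If $p<2$, then for $|y|\ge R/4$ both functions are constant multiples of $t^{1/(2-p)}|y|^{-p/(2-p)}$. In this region we first replace the last factor by $k(|y|)$. Here $k$ agrees with that power on $(0,R/2]$, is smooth with $k'<0$ on $(0,R)$, and equals $(R-\cdot)_+^{p'}$ near $R$ and beyond. Then we define $\tilde u,\tilde v$ as before.

In both cases $\tilde u$ and $\tilde v$ have compact support in $\Omega$. Put
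\[f=\partial_t\tilde u-\Delta_p\tilde u,\qquad g=\partial_t\tilde v-\Delta_p\tilde v-f\qquad\text{for }t\le t_0,\]
and $f=0$ for $t>t_0$. For radial maps, $\Delta_p=\partial_yA(\partial_y\,\cdot)+(N-1)|x|^{-1}A(\partial_y\,\cdot)$. Moreover, $|A(\partial_yU)|+|A(\partial_yV)|\le Ct^{\lambda\beta-1}$. Hence~\eqref{line} gives
\[\|f(t)\|_{L^r}\le C\big(t^{\beta(1/r-a)-1}+t^{\lambda\beta-1}+1\big),\qquad\|g(t)\|_{L^\infty}\le C\big(t^{\lambda\beta-1}+1\big).\]
Recall that $1/2<a<1/r$. It follows that $f\in L^1(0,T;L^r)$ and $g\in L^1(0,t_0;L^2)$, and both are bounded away from $t=0$. As $t\to0$,
\begin{equation}\label{norms}
\|\tilde u(t)\|_{L^r}+\|\tilde v(t)\|_{L^r}\to0,\qquad\|\tilde u(t)-\tilde v(t)\|_{L^2}\ge ct^{\beta(1/2-a)}\to\infty .
\end{equation}

\textbf{The two solutions.} Let $u$ be $\tilde u$, continued beyond $t_0$ as a weak solution. For $\tau<t_0$ let $v_\tau$ be the weak solution on $(\tau,T+1)$ with right-hand side $f$ and with $v_\tau(\tau)=\tilde v(\tau)$. Put $G(t)=\int_0^t\|g\|_{L^2}$. By~\eqref{contr},
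\[\|v_\tau(t)-\tilde v(t)\|_{L^2}\le G(t)\quad(\tau\le t\le t_0),\qquad\|v_{\tau'}(t)-v_\tau(t)\|_{L^2}\le G(\tau)\quad(\tau'<\tau\le t).\]
So $v_\tau$ has a limit $v$ as $\tau\to0$. By continuous dependence, on every interval $(\tau_0,T+1)$ with $\tau_0>0$ the limit is a weak solution, and the gradients converge in $L^p$. We have $\|v(t)-\tilde v(t)\|_{L^2}\le G(t)\to0$ as $t\to0$. By~\eqref{norms}, $u\ne v$, and both belong to $C([0,T];L^r)$ with initial value zero.

\textbf{Approximability.} The shifted maps $u(\cdot+\tau)$ and $v_\tau(\cdot+\tau)$ are weak solutions on $(0,T)$. Their data are $(f(\cdot+\tau),\tilde u(\tau))$ and $(f(\cdot+\tau),\tilde v(\tau))$. These are bounded and converge to $(f,0)$ in $L^1(0,T;L^r)\times L^r$. The shifted maps converge in measure to $u$ and $v$, together with their gradients.

\textbf{Conditions (R1)--(R3).} We apply~\eqref{energy} and~\eqref{trunc} to $v$ on $(\tau,T)$ and let $\tau\to0$. This gives (R1), and by dominated convergence
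\[\frac1L\int_{\{|v|<L\}}|\nabla v|^p\le C\int|f|\frac{|T_L(v)|}L\to0\qquad\text{as }L\to\infty .\]
For (R2) we write the chain rule on $(\tau,T)$ and let $\tau\to0$, using that $v(\tau)\to0$ in $L^1$. The same argument applies to $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:E}(ii)]
Choose $\theta\in(0,\theta_p)$ such that
\[q<\frac{N(\theta+p-1)}{N(p-1)+p\theta}=\frac N{N-\gamma\theta},\]
and take $U,V$ from Proposition~\ref{prop:local}. Since $\gamma(p-1)+p=N-\gamma\theta$, we have $|\Delta_pU|\le C|x|^{\gamma\theta-N}$, and this bound belongs to $L^q_{\rm loc}$. We may assume that $B(0,R)\Subset\Omega$.

\textbf{Localization.} By Lemma~\ref{lem:mod}(a) there is a map $u$ which equals $U$ near $0$, equals $((R-|x|)_+^{p'},0)$ for $|x|\ge R/2$, and is smooth with nonvanishing gradient for $0<|x|<R$. Let $f=-\Delta_pu$ in $\Omega\setminus\{0\}$. Then $f\in L^q$, and $f$ is bounded away from $0$.

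Let $\chi\in C_c^\infty(B(0,1))$ be equal to $1$ on $B(0,1/2)$, and put $\tilde v=u+\chi(x/\varrho)(V-U)$. If $\varrho$ is small, then $\nabla\tilde v\ne0$ for $0<|x|<R$. So $g=-\Delta_p\tilde v-f$ is bounded and supported in $\{\varrho/2\le|x|\le\varrho\}$.

\textbf{Approximation.} By Lemma~\ref{lem:mod}(a) again, there is $U^\flat\in C^\infty(\R^N;\R^2)$ with nonvanishing gradient which equals $U$ for $|x|\ge1/2$. Put $\ve_k=e^{-2\ell k}$. For large $k$ let $u_k=\ve_k^{-\gamma}U^\flat(x/\ve_k)$ in $B(0,\ve_k)$ and $u_k=u$ elsewhere, and let
\[\tilde v_k=u_k+(1-\chi(x/\ve_k))(\tilde v-u).\]
The maps $\ve_k^\gamma\tilde v_k(\ve_k\,\cdot)$ converge to $U^\flat$ in $C^2(\overline{B(0,1)})$. Hence in $B(0,\ve_k)$
\[|\nabla u_k|+|\nabla\tilde v_k|\le C\ve_k^{-\gamma-1},\qquad|\Delta_pu_k|+|\Delta_p\tilde v_k|\le C\ve_k^{\gamma\theta-N}.\]
So $-\Delta_pu_k$ and $f_k:=-\Delta_p\tilde v_k-g$ are bounded functions which equal $f$ outside $B(0,\ve_k)$ and converge to $f$ in $L^q$. In particular, $u$ is approximable.

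\textbf{The second solution.} Let $v_k\in W_0^{1,p}$ be the weak solution to $-\Delta_pv_k=f_k$. Then
\[E_k:=\int_\Omega\E(\nabla v_k,\nabla\tilde v_k)=-\int_\Omega g\cdot(v_k-\tilde v_k).\]
We extend $v_k-\tilde v_k$ by zero and apply the Poincar\'e inequality in a large annulus with inner radius $\varrho/4$. With~\eqref{elem} this gives $E_k\le C(1+E_k)^{1/p}$. Thus $E_k$ is bounded, and by~\eqref{elem}
\begin{equation}\label{vk}
|\nabla v_k|^p\le C|x|^{-(\gamma+1)p}+C\,\E(\nabla v_k,\nabla\tilde v_k).
\end{equation}
So $(v_k)$ is bounded in $W^{1,p}$ outside every ball centred at $0$. A subsequence converges there in $L^p$ to a map $v$.

Fix $\ve>0$ and test the difference of the systems for $v_k$ and $v_l$ with $(1-\chi(x/\ve))^2(v_k-v_l)$. For large $k,l$ the right-hand sides cancel. Together with~\eqref{elem}, this shows that $\nabla v_k\to\nabla v$ in $L^p$ away from $0$. Hence $v$ is approximable, and it is a weak solution away from $0$. By Fatou's lemma and Proposition~\ref{prop:local},
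\[\int_\Omega\E(\nabla v,\nabla\tilde v)<\infty=\int_\Omega\E(\nabla u,\nabla\tilde v).\]
Therefore $v\ne u$.

\textbf{Conditions (R1)--(R3).} Passing to the limit in~\eqref{trunc} and~\eqref{energy} for $v_k$ gives (R1) and (R3). For (R2) we test the system for $v$ with $(1-\chi(x/\ve))DS(v)\vp$. The bound~\eqref{vk} holds for $v$ and $\tilde v$ as well. So the term containing $\nabla\chi$ is at most
\[\frac C\ve\int_{B(0,\ve)}|\nabla v|^{p-1}\le C\ve^{\gamma\theta}+C\ve^{N/p-1}\to0 .\]
The other terms converge by dominated convergence. The same argument applies to $u$.
\end{proof}

\appendix
\section*{Appendices}

\section{Angles}\label{app:angles}

\begin{proof}[Proof of Lemma~\ref{lem:diss}]
Let $\Pi$ be an orthogonal projection in a Euclidean space and let $t>0$. We have
\[\mathrm{Id}+(t-1)\Pi=\frac{t+1}2\Big(\mathrm{Id}+\frac{t-1}{t+1}(2\Pi-\mathrm{Id})\Big),\]
and $2\Pi-\mathrm{Id}$ is an isometry. So this operator turns every vector by an angle of at most $\arcsin(|t-1|/(t+1))$.

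The derivative $A'(\xi)$ is a positive multiple of such an operator with $t=p-1$. We integrate it along the segment from $\eta$ to $\xi$. The cone of half-angle $\alpha$ around $\xi-\eta$ is convex, so it contains $A(\xi)-A(\eta)$.

Multiplication of matrices by $D^2\Psi(w)$ is also a positive multiple of such an operator, now with
\[t=1-(1-\theta_p)\frac{|w|^2}{1+|w|^2}\in(\theta_p,1].\]
Since $(1-\theta_p)/(1+\theta_p)=\cos\alpha$, for $|w|\le M$ it turns $\xi-\eta$ by at most $\pi/2-\alpha-\ve_M$, with some $\ve_M>0$. Thus the angle between $A(\xi)-A(\eta)$ and $D^2\Psi(w)(\xi-\eta)$ is at most $\pi/2-\ve_M$. Their product is at least $c_M|A(\xi)-A(\eta)||\xi-\eta|\ge c_M\E(\xi,\eta)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:real}]
For $\zeta=\varrho e^{it}$ put
\[G(\zeta)=A'(\zeta)1=\tfrac12\varrho^{p-2}\big(p+(p-2)e^{2it}\big).\]
The derivative of $\arg G$ in $t$ has the sign of $(p-2)(p\cos2t+p-2)$. It does not vanish on $(-t_*,t_*)$, where $t_*=\frac12\arccos((2-p)/p)$. At the two ends of this interval $\arg G$ takes the values $\pm\alpha$. Since $p\ne2$, the map $G$ is a diffeomorphism of the sector $\{|\arg\zeta|<t_*\}$ onto $\Sigma$. Part (a) follows from $A'(\zeta\eta/|\eta|)\eta=G(\zeta)\eta$.

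For (b) we may assume that $K$ is convex. Let $G_\ve(\zeta)=(A(\zeta+\ve)-A(\zeta))/\ve$. As $\ve\to0$, the maps $G_\ve\circ G^{-1}$ converge to the identity in $C^1$ on a compact convex neighbourhood $K'\subset\Sigma$ of $K$. By the contraction principle, for small $\ve$ they have a Lipschitz right inverse $K\to K'$. Its composition with $G^{-1}$ is the required map $\zeta$.
\end{proof}

\section{Entropy identities}\label{app:ent}

\begin{proof}[Proof of Lemma~\ref{lem:ent}]
We recall the following chain rule, cf.~\cite{Po}. Let $Z$ be a bounded vector-valued function in $L^p(0,T;W_0^{1,p})$ with $\partial_tZ=\dv F+G$, where $F\in L^{p'}$ and $G\in L^1$. Then $Z\in C([0,T];L^2)$, and for smooth $\tilde H$ with $D\tilde H(0)=0$
\begin{equation}\label{chain}
\int_\Omega\tilde H(Z(t))-\int_\Omega\tilde H(Z(0))=\int_{\Omega_t}\big(G\cdot D\tilde H(Z)-F:\nabla D\tilde H(Z)\big).
\end{equation}
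Indeed, extend $Z$ in time by reflection. The formula holds for the time mollifications of $Z$. Applied to their differences with $\tilde H=|\cdot|^2$, it shows that they are Cauchy in $C([0,T];L^2)$. They are uniformly bounded and converge in $L^p(0,T;W_0^{1,p})$, so one can pass to the limit.

(a) Let $\supp H\subset B(0,R/2)$. Take $h\in C_c^\infty(\R^m;[0,1])$ equal to $1$ on $B(0,R)$, and $\chi\in C_c^\infty((-1/2,1/2))$ equal to $1$ near $0$. Put
\[\Theta(u)=(h(u)u,\,1-h(u))\in\R^{m+1},\qquad\tilde H(a,a',b,b')=H(a,b)\chi(a')\chi(b').\]
Then $\tilde H(\Theta(u),\Theta(v))=H(u,v)$ for all $u,v\in\R^m$. This is clear when $|u|,|v|\le R$. If $|u|>R$, then either $h(u)\le1/2$ or $|h(u)u|>R/2$, and both sides vanish. The case $|v|>R$ is the same.

Up to a constant, each component of $\Theta$ belongs to $C_c^\infty(\R^m)$. By (R1) and (R2), formula~\eqref{chain} applies to $Z=(\Theta(u),\Theta(v))$, and $Z(0)=(\Theta(u_0),\Theta(v_0))$. The product rule turns it into the identity in (a). In the elliptic case we test the equation for $Z$ with $D\tilde H(Z)\in W_0^{1,p}\cap L^\infty$.

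(b) By convexity,
\[A(\nabla u):D^2H(u)\nabla u=|\nabla u|^{p-2}\sum_iD^2H(u)\partial_iu\cdot\partial_iu\ge0 .\]
Apply (a) to the pair $(u,0)$ and the function $H(u)h((u,v)/L)$, with $h$ as in the proof of Proposition~\ref{prop:cauchy}. In the Hessian of this function, the terms with derivatives of $h$ are $O(1/L)$ and supported in $\{|u|\le2L\}$. Their contribution tends to zero by (R3). In the gradient, such terms are bounded and supported in $\{|u|\ge L\}$, so their contribution tends to zero as well. We conclude by Fatou's lemma as $L\to\infty$.
\end{proof}

\section{Modifications of smooth maps}\label{app:mod}

\begin{proof}[Proof of Lemma~\ref{lem:mod}]
(a) Let $\chi$ be a smooth function which is compactly supported in the given neighbourhood and equals $1$ near $\{\nabla U=0\}$. The image of $\nabla U$ is a null set in $\R^{2\times N}$, because $2N>N$. Take a small matrix $E$ outside this image. The gradient of $U-\chi(x)Ex$ does not vanish in the interior of $\{\chi=1\}$, by the choice of $E$. It does not vanish elsewhere, by the smallness of $E$.

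(b) On $K$ the function $|\nabla U|$ is bounded from above and below. Finitely many small balls with disjoint closures in $K$ cover $K$ up to a set of arbitrarily small measure. So it suffices to make the integral small on one small ball, say $B=B(0,\varrho)$, without changing $U$ outside $B$.

Let $p>2$. We may assume that $|\partial_eU|\ge c>0$ on $B$ for some unit vector $e$. Take a unit vector $e'\perp e$, and a smooth function $\chi$ which is positive on $B$ and zero elsewhere. In complex notation put $U_\ve=U+\ve\chi(x)\exp(i\,e'\cdot x/\ve^2)$. For small $\ve$ we have $|\partial_eU_\ve|\ge c/2$ on $B$. Moreover, $|\partial_{e'}U_\ve|\to\infty$ pointwise in $B$. By dominated convergence, $\int_B|\nabla U_\ve|^{2-p}\to0$.

Let $p<2$. Take a smooth function $k$ with $0<k'\le C/\ve$, such that $k(t)=\ve t$ for $t\le(1-\ve)\varrho$ and $k(t)=t$ near $\varrho$ and beyond. Put $U_\ve(x)=U(k(|x|)x/|x|)$. This is the composition of $U$ with a diffeomorphism, so its gradient vanishes nowhere. We have $|\nabla U_\ve|\le C\ve$ for $|x|\le(1-\ve)\varrho$, and $|\nabla U_\ve|\le C/\ve$ in the remaining shell. Hence $\int_B|\nabla U_\ve|^{2-p}\le C(\ve^{2-p}+\ve^{p-1})\to0$.
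\end{proof}

\end{document}
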